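\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint,enumerate}
\usepackage[total={16cm,24cm}]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hn}{\mathbb{H}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Gen}{\mathcal{G}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sp}{Sp}

\title[Positive tensors and maximum principles on Heisenberg groups]{Failure of the limiting Sobolev inequality for positive tensors and of the Aleksandrov maximum principle on the Heisenberg groups}
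\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Serre's limiting Sobolev inequality for positive tensors fails on every Heisenberg group with the exponent dictated by the homogeneous dimension $Q$, even for uniformly elliptic tensors. As a consequence, the Aleksandrov--Bakelman--Pucci estimate fails in $L^Q$. In fact, for some $p>Q$ there is a uniformly elliptic horizontal equation in nondivergence form that has a nonzero compactly supported solution in $W^{2,p}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $A$ be a smooth, compactly supported field of symmetric matrices on $\R^d$. The row-wise divergence $\Div$ is, up to sign, the formal adjoint of the Korn operator. It is underdetermined, so the endpoint estimates for elliptic canceling operators \cite{BB,VS} do not apply to it. Positivity can however take the place of ellipticity. Write $\Po$ for the cone of positive definite matrices, and $\Po_\Lambda$ for the cone of those whose largest eigenvalue is at most $\Lambda$ times the smallest. The following statements hold on $\R^d$.
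\begin{enumerate}[(a)]
\item Serre's inequality \cite{Serre}: if $A\ge0$, then
\begin{equation}\label{eq:serre}
\|(\det A)^{1/d}\|_{L^{d/(d-1)}}\le C\|\Div A\|_{L^1}.
\end{equation}
In particular, $\|A\|_{L^{d/(d-1)}}\le C_\Lambda\|\Div A\|_{L^1}$ if $A$ takes values in $\Po_\Lambda\cup\{0\}$. For $A=uI$ this is the Gagliardo--Nirenberg--Sobolev inequality.
\item The Aleksandrov--Bakelman--Pucci estimate \cite[Theorem 9.1]{GiTr}: if $\Omega$ is a bounded domain, $a$ is measurable, $I\le a\le\Lambda I$ and $u=0$ on $\partial\Omega$, then
\[
\sup_\Omega|u|\le C\|a:D^2u\|_{L^d(\Omega)}.
\]
\item Solutions of $a:D^2u=0$ in $W^{2,d}$ obey the maximum principle \cite[Chapter 9]{GiTr}.
\end{enumerate}
The exponents in (a) and (b) are conjugate, and both proofs rest on determinants of Hessians of convex functions.

We consider these statements on the Heisenberg group $G=\Hn^n$. It has $m=2n$ horizontal vector fields $X_1,\dots,X_m$ and homogeneous dimension $Q=m+2$. Matrices are now of size $m\times m$, and
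\[
(\Div A)_i=\sum_{j=1}^mX_jA_{ij},\qquad (D^2u)_{ij}=\tfrac12(X_iX_j+X_jX_i)u .
\]
Building on \cite{CVS}, Van Schaftingen and Yung \cite{VSY} showed that a large class of linear limiting inequalities, including the Korn--Sobolev inequality, pass to stratified groups when $d$ is replaced by $Q$. The same substitution turns (a) and (b) into
\begin{gather}
\label{eq:sob}
\|A\|_{L^{Q/(Q-1)}(G)}\le C_\Lambda\|\Div A\|_{L^1(G)}\qquad\text{for } A\in C^\infty_c(G;\Po_\Lambda\cup\{0\}),\\
\label{eq:abp}
\sup_\Omega|u|\le C\|a:D^2u\|_{L^p(\Omega)}\qquad\text{with }p=Q .
\end{gather}

There are good reasons to expect both. For diagonal tensors, \eqref{eq:sob} follows from the Loomis--Whitney inequality of F\"assler and Pinamonti \cite{FP}. By the structure theorem of De Philippis, Gervani, Massaccesi and Vittone \cite{DGMV}, a divergence-free measure with values in $\Po_\Lambda$ has no singular part. Danielli, Garofalo and Nhieu \cite{DGN} showed that \eqref{eq:abp} fails for each $p<Q$, by means of radial examples that degenerate as $p\to Q$. Whether \eqref{eq:abp} holds for $p=Q$ has been a well-known problem in subelliptic theory since then. We refer to \cite{GM,GaTo,BCK} for maximum principles for convex functions, and to \cite{AGT} for operators with restricted ellipticity.

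We prove that \emph{both \eqref{eq:sob} and \eqref{eq:abp} are false on every Heisenberg group}, and by a margin in the exponent. For each $n\ge1$ there are $\Lambda>1$ and $q<Q/(Q-1)$ such that even the weaker inequality
\begin{equation}\label{eq:weaker}
\|A\|_{L^q(G)}\le C\bigl(\|A\|_{L^1(G)}+\|\Div A\|_{L^1(G)}\bigr)
\end{equation}
fails on $C_c^\infty(G;\Po_\Lambda\cup\{0\})$, for tensors supported in a fixed ball (Theorem~\ref{thm:main}). For the conjugate exponent $p>Q$, we obtain a measurable $a$ with $I\le a\le2\Lambda I$ and a function $u$ such that
\begin{equation}\label{eq:compact}
u\in W^{2,p}(G),\qquad u\ne0,\qquad \supp u\text{ is compact},\qquad a:D^2u=0\ \text{ a.e.}
\end{equation}
(Theorem~\ref{thm:solution}). Here $W^{2,p}(G)$ is the horizontal Sobolev space. Since $p>Q$, the horizontal gradient of $u$ is H\"older continuous \cite{Fo}. Thus (c) fails too. The estimate \eqref{eq:abp} fails for this $p$ even when $a$ and $u$ are smooth (Corollary~\ref{cor:abp}). On $\Hn^1$, where $Q=4$, one can take any
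\[
4<p<\frac{7+4\sqrt3}{3}=4.64\ldots
\]
If no bound on the ellipticity is imposed, the analogue of \eqref{eq:weaker} with $(\det A)^{1/m}$ on the left fails for all $q>(Q+1)/Q$ (Theorem~\ref{thm:det}).

The constant $\Lambda$ cannot be close to $1$. Indeed, for such $\Lambda$, the $L^p$ estimate for the sub-Laplacian (\cite{Fo}, or \cite[Theorem 3.3]{VSY}) rules out \eqref{eq:compact} by perturbation. We do not determine the optimal exponents, and we do not treat other stratified groups.

The failure is caused by oscillation. Consider a divergence-free tensor $bI+N$ with $N$ trace-free. On $\R^d$ one has $\|N\|_{L^2}^2\ge\frac d{d-1}\|b\|_{L^2}^2$, which is the second variation of \eqref{eq:serre} at the identity. The corresponding constant for the exponent $Q/(Q-1)$ on $\Hn^n$ would be $\frac m{Q-1}$. However, tensors built on the ground state of the sub-Laplacian reach $\frac mQ$ (Lemma~\ref{lem:ground}). Repeating such a perturbation at smaller and smaller scales gains an unbounded factor, but it destroys the ellipticity. We restore the ellipticity by focusing the tensor along horizontal lines, at a cost that does not depend on how much of it was lost (Proposition~\ref{prop:focus}).

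The two steps are combined by means of a quasiconcave envelope, a device that has been used for Ornstein's non-inequality in \cite{KK,KSW}. The final self-similar iterations are in the spirit of the staircase constructions of \cite{CFM,AFS}. Horizontal Hessians were already known to satisfy non-Euclidean $L^2$ identities; see \cite{DM} for the sharp Cordes constant and \cite{GM} for the Monge--Amp\`ere operator. The Appendix uses a commutator argument similar to the one in \cite[Example 3.3]{VSY}.

\section{Set up and preliminaries}

Let $J(v',v'')=(-v'',v')$ on $\R^m=\R^n\times\R^n$, and let $\omega(v,w)=Jv\cdot w$. We realize $G$ as $\R^m\times\R$ with the product
\[
(x,t)(y,s)=\bigl(x+y,\,t+s+\tfrac12\omega(x,y)\bigr),
\]
Lebesgue measure, and the dilations $\delta_r(x,t)=(rx,r^2t)$. We put $\exp v=(v,0)$ and
\[
T=\partial_t,\qquad X_j=\partial_{x_j}+\tfrac12\omega(x,e_j)T,\qquad \Delta=\sum_{j=1}^mX_j^2,\qquad Du=(X_1u,\dots,X_mu),
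\]
so that $[X_i,X_j]=\omega(e_i,e_j)T$. The space $W^{2,p}(G)$ consists of the functions $u$ such that $u$, $X_iu$ and $X_iX_ju$ are in $L^p(G)$.

Let $U_R=\{|x|^4+16t^2<R^4\}$ and $U=U_1$. These are the balls about the origin of a left-invariant distance. Every ball is the image of $U$ under a \emph{similarity} $\zeta\mapsto\xi\,\delta_r\zeta$. By Vitali's theorem, a bounded open set can be filled, up to arbitrarily small measure, with finitely many disjoint balls of arbitrarily small radii.

We write $\Sy$ for the real symmetric $m\times m$ matrices, with the inner product $M:M'=\tr(MM')$ and the norm $|M|$. The smallest eigenvalue of $M$ is $\lmin(M)$. For an open set $\Omega\subset G$, let
\[
\B(\Omega)=\{B\in C_c^\infty(\Omega;\Sy):\Div B=0\}.
\]
Testing $\Div B=0$ against the coordinates $x_j$ gives
\begin{equation}\label{eq:mean}
\int_GB=0\qquad\text{for }B\in\B(G).
\end{equation}
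The space $\B(G)$ is invariant under composition with similarities. Let $\Sp$ be the group of matrices that preserve $\omega$, and let $K\simeq U(n)$ be its subgroup of orthogonal matrices. Each $g\in\Sp$ acts on $G$ by the measure-preserving automorphism $g(x,t)=(gx,t)$. By the chain rule, if $B\in\B(G)$, then
\[
B^g(\xi)\coloneqq g\,B(g^{-1}\xi)\,g^t
\]
also defines an element of $\B(G)$.

We call $\Phi\colon\Po\to(0,\infty)$ \emph{admissible of degree $q$} if it is nondecreasing for the order of matrices and $\Phi(sM)=s^q\Phi(M)$ for all $s>0$. Such a function is continuous, because $e^{-\eps}M\le M'\le e^\eps M$ when $M'$ is close to $M$. We call it \emph{quasiconcave} if
\begin{equation}\label{eq:qc}
\fint_\Omega\Phi(M+B)\le\Phi(M)
\end{equation}
whenever $\Omega$ is bounded and open, $M\in\Po$, $B\in\B(\Omega)$, and $M+B$ takes values in $\Po$. This condition can be written as $\int_G(\Phi(M+B)-\Phi(M))\le0$, so by dilation it suffices to check it for $\Omega=U$. If $\Phi$ is admissible and quasiconcave, then so is $M\mapsto\Phi(gMg^t)$ for each $g\in\Sp$, as one sees by using $B^g$.

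\begin{lemma}\label{lem:envelope}
Let $F$ be admissible of degree $q$, and set
\[
\Phi(M)=\sup\Bigl\{\fint_UF(M+B):B\in\B(U),\ M+B\in\Po\text{ everywhere}\Bigr\}.
\]
If $\Phi(I)<\infty$, then $\Phi\ge F$, and $\Phi$ is admissible of degree $q$ and quasiconcave.
\end{lemma}

\begin{proof}
Clearly $\Phi\ge F$, and $\Phi$ is nondecreasing and homogeneous. Hence it is finite and admissible.

Let $M$ and $B$ be as in \eqref{eq:qc} with $\Omega=U$, and let $\eps>0$. Fill $U$, up to measure $\eps$, with disjoint balls $V_k$ so small that
\[
(1-\eps)(M+B)\le M_k\le M+B\quad\text{on }V_k
\]
for some constant matrices $M_k\in\Po$. Using a similarity, choose $B_k\in\B(V_k)$ such that $M_k+B_k\in\Po$ and $\fint_{V_k}F(M_k+B_k)\ge(1-\eps)\Phi(M_k)$. Then $B+\sum_kB_k$ is a competitor for $\Phi(M)$, so
\[
|U|\Phi(M)\ge\sum_k\int_{V_k}F(M_k+B_k)\ge(1-\eps)^{q+1}\sum_k\int_{V_k}\Phi(M+B).
\]
It remains to let $\eps\to0$.
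\end{proof}

\section{Perturbations of the identity}

In this section we show that a quasiconcave function of high degree must be small on some matrices of determinant one.

\begin{proposition}\label{prop:decay}
If $\Phi$ is quasiconcave and admissible of degree $q>(Q+1)/Q$, then
\[
\inf_{g\in\Sp}\Phi(gg^t)=0 .
\]
\end{proposition}

On the first Heisenberg group the same perturbation yields more.

\begin{proposition}\label{prop:H1}
If $n=1$ and $q>(5+3\sqrt3)/8$, then no admissible function of degree $q$ is quasiconcave.
\end{proposition}

Both proofs depend on the following tensor.

\begin{lemma}\label{lem:ground}
For every $\rho>m/Q$ there exists $B=bI+N\in\B(G)$, with $b$ scalar and $NJ=-JN$, such that
\[
\int_Gb^2=1\qquad\text{and}\qquad\int_G|N|^2<\rho .
\]
\end{lemma}

Note that $NJ=-JN$ implies $\tr N=0$.

\begin{proof}
For $1\le\alpha\le n$, let $Z_\alpha=X_\alpha-iX_{\alpha+n}$. These fields commute with each other, and $[Z_\alpha,\bar Z_\gamma]=2i\delta_{\alpha\gamma}T$. Hence
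\begin{equation}\label{eq:comm}
\sum_\gamma\bar Z_\gamma Z_\gamma=\Delta-inT,\qquad
\sum_\gamma\bar Z_\gamma Z_\alpha Z_\gamma=Z_\alpha L,\qquad\text{where }L\coloneqq\Delta-i(n+2)T .
\end{equation}
The operators $\Delta$ and $iT$ commute and are formally self-adjoint, and $L\bar L=\Delta^2+(n+2)^2T^2$ is real. For a real Schwartz function $\phi$, put
\[
b=L\bar L\phi,\qquad\beta_{\alpha\gamma}=-Z_\alpha Z_\gamma\bar L\phi,\qquad
N=\begin{pmatrix}\operatorname{Re}\beta&-\operatorname{Im}\beta\\-\operatorname{Im}\beta&-\operatorname{Re}\beta\end{pmatrix}.
\]
Then $N$ is symmetric and anticommutes with $J$. The tensor $B=bI+N$ is divergence-free, because by \eqref{eq:comm}
\[
(\Div B)_\alpha-i(\Div B)_{\alpha+n}=Z_\alpha b+\sum_\gamma\bar Z_\gamma\beta_{\alpha\gamma}=0 .
\]
Integrating by parts and using \eqref{eq:comm} again, we find
\[
\frac12\int_G|N|^2=\sum_{\alpha,\gamma}\|\beta_{\alpha\gamma}\|_{L^2}^2
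=\bigl\langle(\Delta-inT)b,\bar L\phi\bigr\rangle=\bigl\langle b,(\Delta-inT)\bar L\phi\bigr\rangle .
\]
Taking real parts gives
\begin{equation}\label{eq:normN}
\frac12\int_G|N|^2=\int_Gb\,\bigl(\Delta^2+n(n+2)T^2\bigr)\phi .
\end{equation}

Now choose
\[
\phi(x,t)=\int_0^\infty\chi(\lambda)\,e^{-\lambda|x|^2/4}\cos(\lambda t)\,d\lambda,
\]
with $\chi\in C_c^\infty((0,\infty);\R)$ not identically zero. On functions that are radial in $x$, we have $\Delta=\Delta_x+\frac14|x|^2\partial_t^2$. So the integrand is an eigenfunction of $\Delta$ with eigenvalue $-n\lambda$, and of $T^2$ with eigenvalue $-\lambda^2$. Thus $\Delta^2\phi=-n^2T^2\phi$, which gives
\[
b=4(n+1)T^2\phi\ne0,\qquad\bigl(\Delta^2+n(n+2)T^2\bigr)\phi=2nT^2\phi .
\]
By \eqref{eq:normN},
\[
\int_G|N|^2=\frac n{n+1}\int_Gb^2=\frac mQ\int_Gb^2 .
\]
To finish, approximate $\phi$ in the Schwartz class by functions in $C_c^\infty(G)$, and normalize.
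\end{proof}

Given such a $B$ and a function $\Psi$ that is smooth near $M\in\Po$, define
\[
\Gen\Psi(M)=\int_K\int_G\Psi''(M)\bigl[kB(\xi)k^t,kB(\xi)k^t\bigr]\,d\xi\,dk,
\]
where $dk$ is the normalized Haar measure. Suppose that $\Phi$ is quasiconcave, that $c>0$, and that $c\Psi\le\Phi$ near $M$ with equality at $M$. Then
\begin{equation}\label{eq:touch}
\Gen\Psi(M)\le0 .
\end{equation}
Indeed, \eqref{eq:qc} gives $\int_G(\Psi(M+\eps B^k)-\Psi(M))\le0$ for small $\eps$, and the term of first order in $\eps$ vanishes by \eqref{eq:mean}.

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Suppose that the infimum is positive. The function $M\mapsto\inf_{g\in\Sp}\Phi(gMg^t)$ is then positive at $I$, and hence everywhere by monotonicity and homogeneity. It is admissible, and it is quasiconcave because \eqref{eq:qc} is preserved by infima. We may therefore assume that $\Phi(gMg^t)=\Phi(M)$ for all $g\in\Sp$.

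Since $(q-1)m>m/Q$, we can apply Lemma~\ref{lem:ground} with $\rho=(q-1)m$. For $\Psi_0=\det^{q/m}$ we have
\[
\Psi_0''(I)[B,B]=\frac qm\Bigl(\frac qm(\tr B)^2-|B|^2\Bigr)=\frac qm\bigl((q-1)m\,b^2-|N|^2\bigr),
\]
and consequently
\begin{equation}\label{eq:gain}
\Gen\Psi_0(I)>0 .
\end{equation}
If $n=1$, then $\Phi$ is a multiple of $\Psi_0$, and \eqref{eq:gain} already contradicts \eqref{eq:touch}. In general we use a penalization to find a touching point close to $I$.

By Williamson's theorem \cite{Wi}, every $M\in\Po$ is a positive multiple of $gM'g^t$ for some $g\in\Sp$ and some $M'$ in
\[
\mathcal D=\Bigl\{\diag(\mu_1,\dots,\mu_n,\mu_1,\dots,\mu_n):\mu_i>0,\ \prod_i\mu_i=1\Bigr\}.
\]
The function
\[
\vartheta(M)=\frac{m\tr\bigl((JM)^4\bigr)-\bigl(\tr((JM)^2)\bigr)^2}{(\det M)^{4/m}}
\]
is smooth, homogeneous of degree $0$ and $\Sp$-invariant. On $\mathcal D$ it equals $4\sum_{i<j}(\mu_i^2-\mu_j^2)^2$. Thus $\vartheta\ge0$ on $\Po$. Since $\min_i\mu_i\le1\le\max_i\mu_i$, we also have
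\begin{equation}\label{eq:coercive}
|M-I|^2\le C\vartheta(M)\qquad\text{for }M\in\mathcal D .
\end{equation}

We claim that the smooth function $h=\Gen(\Psi_0\vartheta)$ satisfies
\begin{equation}\label{eq:error}
|h(M)|\le C\vartheta(M)\qquad\text{for }M\in\mathcal D\text{ close to }I .
\end{equation}
If a symmetric matrix $N'$ anticommutes with $J$, then $e^{\eps N'/2}\in\Sp$. So $\Psi_0\vartheta$ vanishes along the curve $\eps\mapsto e^{\eps(b'I+N')}$, for any $b'\in\R$. Its gradient vanishes at the minimum point $I$, and therefore $(\Psi_0\vartheta)''(I)[b'I+N',b'I+N']=0$. This shows that $h(I)=0$. Next, $h$ is invariant under conjugation by $K$, so its restriction to $\mathcal D$ is symmetric in $\mu_1,\dots,\mu_n$. This restriction thus has a critical point at $I$. Hence $h(M)=O(|M-I|^2)$ on $\mathcal D$, and \eqref{eq:error} follows from \eqref{eq:coercive}.

For $s\ge1$, let $\Psi_s=\Psi_0(1-s\vartheta)$. The quotient $\Psi_s/\Phi$ is continuous, $\Sp$-invariant and homogeneous of degree $0$. It is positive at $I$, and it is nonpositive on $\mathcal D$ outside the compact set $\{\vartheta\le1/s\}$. It therefore attains its maximum over $\Po$ at some $M_s\in\mathcal D$, and $M_s\to I$ as $s\to\infty$. Comparing its values at $M_s$ and $I$ gives
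\[
1-s\vartheta(M_s)\ge\frac{\Phi(M_s)}{\Phi(I)}\longrightarrow1,
\]
so $s\vartheta(M_s)\to0$. By \eqref{eq:touch} and \eqref{eq:error},
\[
\Gen\Psi_0(M_s)\le s\,h(M_s)\le Cs\vartheta(M_s)\longrightarrow0,
\]
which contradicts \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H1}]
Suppose that $\Phi$ is admissible of degree $q$ and quasiconcave. The matrices of determinant $1$ in $\Po$ form a hyperbolic plane of curvature $-1$, in which $\diag(e^r,e^{-r})$ is at distance $|r|$ from $I$. The group $\Sp$ acts transitively on it by isometries, and $K$ acts by rotations about $I$.

The first Dirichlet eigenvalue of a hyperbolic disc tends to $1/4$ as the radius tends to infinity \cite[Chapter II]{Ch}. The assumption on $q$ gives $32q^2-40q-1>0$. So we can choose $\rho>1/2$, and a disc with first eigenvalue $\sigma$, such that
\begin{equation}\label{eq:choice}
\frac{q(q-1)}2-\Bigl(\frac q2+\frac\sigma4\Bigr)\frac\rho2>0 .
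\end{equation}
Let $\psi>0$ be the corresponding eigenfunction, and put $\Psi(M)=(\det M)^{q/2}\psi(M/\sqrt{\det M})$. The quotient $\Psi/\Phi$ attains its maximum at an interior point $gg^t$ of the disc. After replacing $\Phi$ and $\Psi$ by $\Phi(g\cdot g^t)$ and $\Psi(g\cdot g^t)$, we may assume that this point is $I$. Then $\Gen\Psi(I)\le0$, where $B$ is given by Lemma~\ref{lem:ground}.

The eigenvalues of $I+\eps B$ are $1+\eps b\pm\eps\nu$, where $\nu^2=|N|^2/2$. The normalization of this matrix lies at distance $|\eps\nu|+O(\eps^2)$ from $I$. The mean of $\psi$ over the circle of radius $r$ about $I$ is $\psi(I)(1-\sigma r^2/4)+O(r^3)$. Therefore
\[
\int_K\Psi(I+\eps kBk^t)\,dk=\psi(I)\Bigl[1+\eps qb+\eps^2\Bigl(\frac{q(q-1)}2b^2-\Bigl(\frac q2+\frac\sigma4\Bigr)\nu^2\Bigr)\Bigr]+O(\eps^3).
\]
Since $\int b^2=1$ and $\int\nu^2<\rho/2$, \eqref{eq:choice} gives $\Gen\Psi(I)>0$, a contradiction.
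\end{proof}

\section{Focusing along horizontal lines}

At the degree $Q/(Q-1)$, scaling provides a bound in the direction opposite to Proposition~\ref{prop:decay}.

\begin{proposition}\label{prop:focus}
If $\Phi$ is quasiconcave and admissible of degree $q=Q/(Q-1)$, then
\[
\inf_{g\in\Sp}\Phi(gg^t)>0 .
\]
\end{proposition}

We shall concentrate a tensor on $m$ thin horizontal tubes that cross in a box, as in the standard test functions for the Loomis--Whitney inequality. The difficulty is to cut off the tubes without creating divergence or losing positivity. The next two lemmas take care of this.

For $\xi\in G$ and $v\in\R^m$, consider the measure with values in the positive semidefinite matrices
\[
[\xi,v]=v\otimes v\int_0^1\delta_{\xi\exp(sv)}\,ds,
\]
where $\delta_\zeta$ denotes the Dirac mass at $\zeta$. The fundamental theorem of calculus gives
\begin{equation}\label{eq:segment}
\Div[\xi,v]=v\,(\delta_\xi-\delta_{\xi\exp v}).
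\end{equation}

\begin{lemma}\label{lem:fan}
There exists a compactly supported $\Sy$-valued measure $P$ such that $\Div P$ is smooth and
\[
P\ge\sum_{i=1}^m\bigl([0,e_i]+[0,-e_i]\bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:solve}
If $P$ is a compactly supported $\Sy$-valued measure and $\Div P$ is smooth, then $\Div P=\Div S$ for some $S\in C_c^\infty(G;\Sy)$.
\end{lemma}

Lemma~\ref{lem:solve} is proved in the Appendix.

\begin{proof}[Proof of Lemma~\ref{lem:fan}]
Let $w_1,w_2$ be independent random vectors in $\R^m$, with a smooth even density supported in $\{|w|\le1/2\}$. For $v_0\in\{\pm e_1,\dots,\pm e_m\}$, put
\[
v_1=v_0+w_1,\qquad v_2=v_1+w_2,\qquad\xi_0=0,\qquad\xi_{j+1}=\xi_j\exp v_j,
\]
and let
\[
P=\sum_{v_0}\mathbb E\bigl([\xi_0,v_0]+[\xi_1,v_1]+[\xi_2,v_2]\bigr).
\]
The lower bound on $P$ is clear. By \eqref{eq:segment},
\[
\Div P=\sum_{v_0}\mathbb E\bigl(v_0\delta_0+w_1\delta_{\xi_1}+w_2\delta_{\xi_2}-v_2\delta_{\xi_3}\bigr)=-\sum_{v_0}\mathbb E\bigl(v_2\delta_{\xi_3}\bigr),
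\]
because $\sum v_0=0$, and $w_j$ has mean zero and is independent of $\xi_j$.

The map
\[
(v_1,v_2)\mapsto\exp v_1\exp v_2=\bigl(v_1+v_2,\tfrac12\omega(v_1,v_2)\bigr)
\]
is a submersion wherever $v_1+v_2\ne0$. Indeed, the variation $(w,-w)$ fixes $v_1+v_2$ and changes $\omega(v_1,v_2)$ by $\omega(w,v_1+v_2)$. In our case $|v_1+v_2-2v_0|\le3/2$, so $v_1+v_2\neq0$. Thus each $\mathbb E(v_2\delta_{\xi_3})$ is the image of a smooth compactly supported density under a submersion, and it is smooth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:focus}]
Fix $P$ and $S$ as in the two lemmas. Fix also $\eta_0\in C_c^\infty(U_3)$ with $\eta_0\ge0$ and $\eta_0=1$ on $U_2$.

By the Cartan decomposition of $\Sp$, it suffices to consider $g=k\diag(d_1,\dots,d_m)^{1/2}$, where $k\in K$, $d_i>0$ and $d_\alpha d_{\alpha+n}=1$ for $\alpha\le n$. Choose $r\in(0,1]$ so small that $\ell_i\coloneqq r/d_i\le1$ for all $i$. Since $\ell_\alpha\ell_{\alpha+n}=r^2$, the map
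\[
\theta(x,t)=(\ell_1x_1,\dots,\ell_mx_m,r^2t)
\]
is an automorphism of $G$. Its Jacobian is $r^Q$, and $\theta(U_3)\subset U_3$. Let $\eta=r^{-Q}\eta_0\circ\theta^{-1}$, so that $\int\eta=\int\eta_0$. Define
\[
B=\eps\,\eta*(P-S),\qquad\text{where }(\eta*P)(\xi)=\int_G\eta(\xi\zeta^{-1})\,dP(\zeta).
\]
The tensor $B$ is smooth. It is divergence-free, being a superposition of left translates of $P-S$. Its support lies in a ball $U_R$ that does not depend on $g$. Moreover, we can fix $\eps>0$ independently of $g$ so that $\eps|\eta*S|\le1/2$. Then
\[
I+B\ge\tfrac12I+\eps\,\eta*P\ge\tfrac12I .
\]
If $\xi\in\theta(U)$ and $|s|\le\ell_i$, then $\xi\exp(se_i)\in\theta(U_2)$. So for $\xi\in\theta(U)$,
\[
(\eta*P)(\xi)\ge\sum_{i=1}^me_i\otimes e_i\int_{-1}^1\eta(\xi\exp(se_i))\,ds\ge2r^{-Q}\diag(\ell_1,\dots,\ell_m).
\]
As $d_i\ell_i=r$, it follows that $gg^t+B^g\ge2\eps r^{1-Q}I$ on the set $g\theta(U)$, whose measure is $r^Q|U|$. Applying \eqref{eq:qc} in $\Omega=gU_R$, we obtain
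\[
|U_R|\,\Phi(gg^t)\ge r^Q|U|\,(2\eps r^{1-Q})^q\,\Phi(I)=(2\eps)^q|U|\,\Phi(I).
\]
The right-hand side does not depend on $g$.
\end{proof}

\section{Failure of the \texorpdfstring{$L^1$}{L1} estimates}

We can now construct the tensors announced in the Introduction.

\begin{theorem}\label{thm:main}
For every $n\ge1$ there exist $\Lambda>1$, an exponent $q$ with $1<q<Q/(Q-1)$, and tensors $B_j\in\B(U)$, such that $A_j=I+B_j$ takes values in $\Po_\Lambda$ and
\[
\lim_{j\to\infty}\int_U|A_j|^q=\infty .
\]
When $n=1$, one can take any $q$ with $(5+3\sqrt3)/8<q<4/3$, and $\Lambda$ depending on $q$.
\end{theorem}

Let $\chi\in C_c^\infty(G)$ be nonnegative and equal to $1$ on $U$. Then $\Div(\chi A_j)=D\chi$, and by \eqref{eq:mean} the integral $\int\tr(\chi A_j)=m\int\chi$ does not depend on $j$. So the tensors $\chi A_j$ violate \eqref{eq:weaker}. By H\"older's inequality they violate \eqref{eq:sob} as well. The same cutoff turns the next result into a counterexample to the determinant form of the inequality.

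\begin{theorem}\label{thm:det}
For every $n\ge1$ and $q>(Q+1)/Q$ there exist $B_j\in\B(U)$ such that $I+B_j$ takes values in $\Po$ and $\int_U\det(I+B_j)^{q/m}\to\infty$.
\end{theorem}

\begin{proof}
Otherwise Lemma~\ref{lem:envelope} gives an admissible quasiconcave function $\Phi\ge\det^{q/m}$ of degree $q$. Then $\Phi(gg^t)\ge1$ for all $g\in\Sp$, contrary to Proposition~\ref{prop:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $q=Q/(Q-1)$, which is larger than $(Q+1)/Q$. By Propositions~\ref{prop:decay} and~\ref{prop:focus}, no admissible function of degree $q$ is quasiconcave. When $n=1$, Proposition~\ref{prop:H1} allows us to start instead with any $q>(5+3\sqrt3)/8$.

Applying Lemma~\ref{lem:envelope} to $F=\lmin^q$, we obtain $B\in\B(U)$ such that $A=I+B$ takes values in $\Po$ and
\[
\fint_U\lmin(A)^q>2^q+1 .
\]
The integral of $\lmin(A)^q$ over the open set $\{\lmin(A)>2\}\subset U$ then exceeds $|U|$. So there are finitely many disjoint balls $V_k\subset U$ and numbers $\mu_k\ge2$ such that
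\begin{equation}\label{eq:block}
A\ge\mu_kI\ \text{ on }V_k,\qquad\gamma\coloneqq\frac1{|U|}\sum_k\mu_k^q|V_k|>1 .
\end{equation}
The strict inequality persists if $q$ is decreased slightly, and we may thus assume that $1<q<Q/(Q-1)$. Fix $\kappa\in(0,1)$ such that $\kappa I\le A\le\kappa^{-1}I$.

Let $\tau_k$ be the similarity that maps $U$ onto $V_k$. Define $B_j\in\B(U)$ by
\[
B_1=B,\qquad B_{j+1}=B+\sum_k\mu_k\,B_j\circ\tau_k^{-1}.
\]
Given $j$ and $\xi\in U$, let $k_1,\dots,k_l$ be the longest string with $0\le l\le j-1$ such that $\xi\in\tau_{k_1}\cdots\tau_{k_l}(U)$. For $0\le i\le l$, put $\xi_i=(\tau_{k_1}\cdots\tau_{k_i})^{-1}\xi$ and $\pi_i=\mu_{k_1}\cdots\mu_{k_i}$, with $\xi_0=\xi$ and $\pi_0=1$. Then
\[
A_j(\xi)=I+\sum_{i=0}^l\pi_iB(\xi_i)=\sum_{i=0}^{l-1}\pi_i\bigl(A(\xi_i)-\mu_{k_{i+1}}I\bigr)+\pi_lA(\xi_l).
\]
For $i<l$ we have $\xi_i\in V_{k_{i+1}}$, so $0\le A(\xi_i)-\mu_{k_{i+1}}I\le\kappa^{-1}I$ by \eqref{eq:block}. Also $\sum_{i\le l}\pi_i\le2\pi_l$, because $\mu_k\ge2$. Hence
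\[
\kappa\pi_lI\le A_j(\xi)\le2\kappa^{-1}\pi_lI,
\]
and $A_j$ takes values in $\Po_\Lambda$ with $\Lambda=2\kappa^{-2}$. Finally, summing over the strings of length $j-1$ gives
\[
\int_U\lmin(A_j)^q\ge\kappa^q\gamma^{j-1}|U|\longrightarrow\infty.\qedhere
\]
\end{proof}

\section{Applications to the maximum principle}

Throughout this section, $\Lambda$ and $q$ are as in Theorem~\ref{thm:main}, and $p=q/(q-1)$, so that $p>Q$. When $n=1$, $p$ can be any number in the interval $(4,(7+4\sqrt3)/3)$.

\begin{theorem}\label{thm:solution}
For every $u_0\in C_c^\infty(G)$ and $\eps>0$, there exist $u\in W^{2,p}(G)$ and a Borel map $a\colon G\to\Sy$ such that
\[
I\le a\le2\Lambda I,\qquad a:D^2u=0\quad\text{almost everywhere in }G,
\]
and moreover $\supp u\subset\supp u_0$ and $|u-u_0|+|Du-Du_0|\le\eps$.
\end{theorem}

Taking $u_0\ne0$ and $\eps$ small gives \eqref{eq:compact}.

\begin{corollary}\label{cor:abp}
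Let $\Omega\subset G$ be nonempty, bounded and open. There exist $u_k\in C_c^\infty(\Omega)$ and $a_k\in C^\infty(G;\Sy)$, with $I\le a_k\le2\Lambda I$, such that
\[
\sup_\Omega u_k\ge1\qquad\text{and}\qquad\lim_{k\to\infty}\|a_k:D^2u_k\|_{L^p(\Omega)}=0 .
\]
In particular, the Aleksandrov--Bakelman--Pucci estimate \eqref{eq:abp} fails in $L^Q$.
\end{corollary}

We need some notation. For $H\in\Sy$, let $h^+$ and $h^-$ be the traces of the positive and negative parts of $H$, and let $\|H\|=h^++h^-$. Set
\[
\mathcal C=\{H:h^+\le2\Lambda h^-\text{ and }h^-\le2\Lambda h^+\},\qquad
\mathcal E(H)=\max\{h^+-\Lambda h^-,\ h^--\Lambda h^+,\ 0\}.
\]
The cone $\mathcal C$ is closed and contains $0$, and the function $\mathcal E$ is Lipschitz. It follows directly from the definitions that
\begin{align}
\label{eq:E1}\|H\|&\le4\,\mathcal E(H)&&\text{if }H\notin\mathcal C,\\
\label{eq:E2}\mathcal E(H)&\le|A:H|/\lmin(A)&&\text{if }A\in\Po_\Lambda .
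\end{align}
For $H\in\mathcal C\setminus\{0\}$, let $\Pi$ be the orthogonal projection onto the range of the positive part of $H$, and put
\[
\mathbf a(H)=\frac{h^-\Pi+h^+(I-\Pi)}{\min\{h^+,h^-\}} .
\]
For all other $H$, put $\mathbf a(H)=I$. Then $\mathbf a$ is a Borel map, $I\le\mathbf a\le2\Lambda I$, and $\mathbf a(H):H=0$ for $H\in\mathcal C$.

The proofs rely on the following dual form of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:dual}
For every $\delta>0$ there is a linear map $H\mapsto\phi_H$ from $\Sy$ to $C_c^\infty(U)$ such that
\[
\fint_U\mathcal E(H+D^2\phi_H)^p\le\delta\|H\|^p\qquad\text{for all }H\in\Sy .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of the lattice $\Z^m\times\frac12\Z$ under a dilation, so large that the left translates of $U$ by $\Gamma$ are disjoint. The fields $X_i$ descend to the compact manifold $\mathcal M=\Gamma\backslash G$, and $U$ embeds into $\mathcal M$. Let $A$ be equal to the tensor $A_j$ of Theorem~\ref{thm:main} on $U$, and to $I$ on the rest of $\mathcal M$. Then $\Div A=0$ and $\fint_{\mathcal M}A=I$. Put $w=\tr A$ and $\Theta=\fint_{\mathcal M}w^q$. We can make $\Theta$ as large as we wish by choosing $j$ large.

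Since $A$ is symmetric and divergence-free, $A:D^2\psi=\sum_{i,l}X_i(A_{il}X_l\psi)$. Consider the equation
\[
\sum_{i,l}X_i(A_{il}X_l\psi_H)=(\tr H)\frac{w^q}\Theta-A:H\qquad\text{on }\mathcal M .
\]
Its right-hand side is smooth and has mean zero. By the Poincar\'e inequality on $\mathcal M$ and the Lax--Milgram theorem, it has a unique weak solution $\psi_H$ of mean zero, which is linear in $H$. This solution is smooth by H\"ormander's theorem \cite{Ho}, applied to the smooth fields $\sum_l(A^{1/2})_{il}X_l$. We have
\[
A:(H+D^2\psi_H)=(\tr H)\,w^q/\Theta .
\]
Using \eqref{eq:E2}, the bound $w\le m\Lambda\lmin(A)$ and the identity $(q-1)p=q$, we get
\[
\fint_{\mathcal M}\mathcal E(H+D^2\psi_H)^p\le\frac{(m\Lambda\|H\|)^p}{\Theta^p}\fint_{\mathcal M}w^{(q-1)p}=(m\Lambda)^p\,\Theta^{1-p}\|H\|^p .
\]
Fix $j$ so that the right-hand side is at most $\frac\delta2\|H\|^p$.

Now regard $\psi_H$ as a $\Gamma$-periodic function on $G$. Let $\chi\in C_c^\infty(U;[0,1])$, and set $\phi_H=r^2\chi\cdot(\psi_H\circ\delta_{1/r})$. Uniformly on $U$ and for $\|H\|=1$,
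\[
D^2\phi_H=\chi\cdot(D^2\psi_H)\circ\delta_{1/r}+O(r)\qquad\text{as }r\to0 .
\]
If $f$ is continuous and periodic, then $\fint_Uf\circ\delta_{1/r}\to\fint_{\mathcal M}f$ as $r\to0$, and the convergence is uniform over compact families of such $f$. It therefore suffices to choose first $\chi$ equal to $1$ outside a subset of $U$ of small measure, and then $r$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solution}]
For $v\in C_c^\infty(G)$, let
\[
O(v)=\{\xi:D^2v(\xi)\notin\mathcal C\},\qquad e(v)=\int_{O(v)}\|D^2v\|^p .
\]
The set $O(v)$ is open and contained in $\supp v$. We claim that there is a constant $C$ with the following property. For every $v$ and every $\eps'>0$, there exists $\varphi\in C_c^\infty(G)$, supported in $O(v)$, such that
\begin{equation}\label{eq:step}
e(v+\varphi)\le\tfrac12e(v),\qquad\sum_{i,l}\|X_iX_l\varphi\|_{L^p}^p\le Ce(v),\qquad|\varphi|+|D\varphi|\le\eps' .
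\end{equation}

If $O(v)$ is empty, take $\varphi=0$. Otherwise $e(v)>0$, and we apply Lemma~\ref{lem:dual} with $\delta=4^{-p-1}$. Take finitely many disjoint balls $V_k\subset O(v)$, with centers $\xi_k$, radii $r_k$ and similarities $\tau_k\colon U\to V_k$. Put
\[
H_k=D^2v(\xi_k),\qquad\varphi=\sum_kr_k^2\,\phi_{H_k}\circ\tau_k^{-1}.
\]
Let the radii and the measure of $O(v)\setminus\bigcup_kV_k$ tend to zero. Then $|\varphi|+|D\varphi|\to0$ uniformly, and $\sum_k\|H_k\|^p|V_k|\to e(v)$. Since $\phi_H$ is linear in $H$, we have $|X_iX_l\phi_H|\le C\|H\|$, and the second bound in \eqref{eq:step} follows. By the uniform continuity of $D^2v$ and Lemma~\ref{lem:dual},
\[
\limsup\int_{O(v)}\mathcal E(D^2v+D^2\varphi)^p\le\delta\,e(v).
\]
As $O(v+\varphi)\subset O(v)$, \eqref{eq:E1} gives $\limsup e(v+\varphi)\le4^p\delta\,e(v)=e(v)/4$. This proves the claim.

Starting from $u_0$, apply the claim repeatedly, with $\eps'=2^{-k}\eps$ at the $k$-th step. We obtain functions $u_k\in C_c^\infty(G)$, supported in $\supp u_0$, with $e(u_k)\le2^{-k}e(u_0)$. By \eqref{eq:step}, they converge to some $u$ in $W^{2,p}(G)$, and uniformly together with their horizontal gradients. In particular $|u-u_0|+|Du-Du_0|\le\eps$. Moreover,
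\[
\int_G\operatorname{dist}(D^2u_k,\mathcal C)^p\le e(u_k)\longrightarrow0,
\]
so $D^2u\in\mathcal C$ almost everywhere. We conclude by taking $a=\mathbf a(D^2u)$, for a Borel representative of $D^2u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abp}]
Take $u_0\in C_c^\infty(\Omega)$ with $\sup u_0=2$, take $\eps=1$, and let $u_k$ be the smooth functions from the preceding proof. Then $\sup u_k\ge1$. The function $\mathbf a(D^2u_k):D^2u_k$ vanishes outside $O(u_k)$ and equals $\tr D^2u_k$ on $O(u_k)$. Hence its $L^p$ norm is at most $e(u_k)^{1/p}$.

Let $a_k$ be a mollification of $\mathbf a(D^2u_k)$. It still satisfies $I\le a_k\le2\Lambda I$. Since $D^2u_k$ is bounded, a fine enough mollification gives $\|a_k:D^2u_k\|_{L^p}\le e(u_k)^{1/p}+1/k$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:solve}}

Let $\mathcal R=\{\Div S:S\in C_c^\infty(G;\Sy)\}$. Fix $i\in\{1,\dots,m\}$. Let $\mathcal I$ be the set of left-invariant differential operators $R$ such that $(R\psi)e_i\in\mathcal R$ for all $\psi\in C_c^\infty(G)$. This set is a right ideal. We first show that it contains every homogeneous left-invariant operator of degree at least $D_0\coloneqq10m+17$, where $T$ has degree $2$.

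For every $j$ we have $(X_j\psi)e_j=\Div(\psi\,e_j\otimes e_j)\in\mathcal R$. In particular $X_i\in\mathcal I$. For $j\ne i$,
\[
\Div\bigl(X_j^2\psi\,(e_i\otimes e_j+e_j\otimes e_i)\bigr)=(X_j^3\psi)e_i+(X_iX_j^2\psi)e_j .
\]
The last term is in $\mathcal R$, because $X_iX_j^2=X_j(X_iX_j+[X_i,X_j])$. Hence $X_j^3\in\mathcal I$ for all $j$.

Write $X=X_1$ and $Y=X_{n+1}$. Since $[X,Y]=T$ is central, for every $k\ge0$ we have
\[
Y^3X^{k+3}=\sum_{s=0}^3c_{k,s}\,X^{k+3-s}\,Y^{3-s}\,T^s,\qquad\text{with }c_{k,3}\ne0 .
\]
Suppose that $X^{k+1}T^l\in\mathcal I$, and multiply this identity by $T^l$. The left-hand side and the terms with $s<3$ then belong to $\mathcal I$, and so $X^kT^{l+3}\in\mathcal I$. Starting from $X^3\in\mathcal I$, three such steps give $T^9\in\mathcal I$.

Every homogeneous left-invariant operator is a linear combination of monomials $T^sX_1^{\alpha_1}\cdots X_m^{\alpha_m}$ of the same degree. If this degree is at least $D_0$, then either $s\ge9$, and the monomial is in $\mathcal I$, or $\alpha_j\ge11$ for some $j$. In the second case we commute $X_j^{\alpha_j}$ to the left. Each commutator replaces one factor $X_j$ by a factor $T$. So each resulting term either begins with $X_j^3$ or contains $T^9$, and it belongs to $\mathcal I$. This proves the assertion about $\mathcal I$.

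Now let $P$ be as in the lemma. Choose $S_0\in C_c^\infty(G;\Sy)$ with the same moments as $P$ against all polynomials of Euclidean degree less than $D_0$. The fields $X_j$ do not raise the Euclidean degree of a polynomial. Hence $f=\Div(P-S_0)$, which is smooth and compactly supported, has vanishing moments of degree less than $D_0$. It follows that each component has the form
\[
f_i=\sum_{|\alpha|=D_0}\partial^\alpha\psi_\alpha,\qquad\psi_\alpha\in C_c^\infty(G),
\]
where the $\partial^\alpha$ are Euclidean derivatives in $(x,t)$.

Each $\partial^\alpha$ is homogeneous of degree at least $D_0$ with respect to the dilations. It can be written as a finite sum $\sum_\beta p_\beta R_\beta$, where the $p_\beta$ are homogeneous polynomials and the $R_\beta$ are homogeneous left-invariant operators; see \cite[Chapter 1]{FS}. By homogeneity, each $R_\beta$ has degree at least $D_0$. Taking transposes, we get
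\[
\partial^\alpha\psi_\alpha=(-1)^{|\alpha|}\sum_\beta R_\beta^t(p_\beta\psi_\alpha),\qquad\text{with }R_\beta^t\in\mathcal I .
\]
Thus $f_ie_i\in\mathcal R$ for every $i$, and $\Div P=f+\Div S_0\in\mathcal R$.\qed

\end{document}
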